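# EQUIDISTRIBUTION OF THE SIGNS OF FOURIER COEFFICIENTS OF ARBITRARY CUSP FORMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic cusp form of integral weight, or a Maass cusp form, for a congruence subgroup, and suppose that its Fourier coefficients are real. We prove that asymptotically half of the non-zero coefficients are positive, without assuming that $f$ is a Hecke eigenform. The same holds in almost all intervals that are long compared with the mean gap between non-zero coefficients. If $f$ is not lacunary, we also show that consecutive non-zero coefficients have opposite signs exactly half of the time, in logarithmic density.

## 1. Introduction

### 1.1. Signs of Hecke eigenvalues

In this paper a *cusp form* is a holomorphic cusp form of integral weight $k\ge1$, or a Maass cusp form of weight $0$, for a congruence subgroup. We assume that its Fourier coefficients $a(n)$, $n\ge1$, are real and not all zero. Put $s(n)=\operatorname{sgn}a(n)$ and
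$$N(x)=\#\{n\le x:a(n)\ne0\},\qquad N^\pm(x)=\#\{n\le x:\pm a(n)>0\}.$$
Let $S(x)$ be the number of sign changes of $(a(n))_{n\le x}$ after the zero terms are deleted.

For holomorphic forms, both signs are classically known to occur infinitely often [KKP]. Much more is known for Hecke eigenforms, because $s$ is then multiplicative. Lau and Wu [LW] obtained a positive proportion of each sign. Matomäki and Radziwiłł [MR1], and independently Elliott and Kish [EK], obtained the equidistribution
$$N^+(x)\sim N^-(x).\tag{1.1}$$
The paper [MR1] also proves $S(x)\asymp N(x)$ for eigenforms of level one. Mangerel [Ma] and Jääsaari [Jä] have since studied signs of eigenvalues through the theory of multiplicative functions in short intervals [MR2].

### 1.2. The case of an arbitrary cusp form

Many natural cusp forms are not eigenforms. Examples are $\Delta^2$, the generating series of the traces of Hecke operators, and differences of theta series. Their signs are no longer multiplicative.

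For holomorphic forms of weight $k\ge2$, Serre [Ser, Théorème 17] showed that $N(x)\asymp x(\log x)^{-1/2}$ on the span of the CM forms, and that $N(x)\asymp x$ otherwise. Matomäki and Radziwiłł [MR1, §1] raised the problem of signs for the cuspidal part of a theta series. They suggested that Selberg's techniques for linear combinations of $L$-functions would be needed. Recently Das and Sarkar [DS] proved that $S(x)\asymp N(x)$ for every holomorphic cusp form of integral weight. Their argument compares sums with sieve weights, and gives each sign an unspecified positive proportion.

To our knowledge, (1.1) has remained open for general cusp forms, even for $\Delta^2$. We prove it in all cases.

**Theorem 1.1.** *For every cusp form,*
$$N^+(x)\sim N^-(x)\sim\tfrac12N(x).$$
*If the form is holomorphic, there are $\rho>0$ and $0\le\beta<1$ such that $N^\pm(x)\sim\frac\rho2\,x(\log x)^{-\beta}$.*

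The second assertion turns Serre's estimates into asymptotic formulas. We deduce the first from a statement about short intervals.

**Theorem 1.2.** *For every cusp form there is $c>0$ with the following property. Given $\varepsilon>0$, there is $A$ such that, if $X$ is large and $AX/N(X)\le h\le X^{1/40}$, then*
$$\sum_{y<n\le y+h}|s(n)|\ge c\,h\frac{N(X)}X,\qquad\Big|\sum_{y<n\le y+h}s(n)\Big|\le\varepsilon\sum_{y<n\le y+h}|s(n)|$$
*for all $y\in[X,2X]$ outside a set of measure at most $\varepsilon X$. In particular $S(x)\asymp N(x)$.*

The lower bound on $h$ has the best possible order, since $X/N(X)$ is the mean gap between non-zero coefficients. The last assertion recovers the result of [DS] quoted above and extends it to Maass forms. For non-lacunary forms we can also find the exact proportion of sign changes.

**Theorem 1.3.** *Suppose that $N(x)\ne o(x)$. Then $N(x)\sim\rho x$ for some $\rho>0$, and for each fixed $\ell\ge1$,*
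$$\sum_{n\le x}\frac{s(n)s(n+\ell)}n=o(\log x).$$
*Moreover, the set of $n$ such that $a(n)\ne0$ and the next non-zero coefficient has the opposite sign has logarithmic density $\rho/2$.*

By Serre's theorem, this applies to every holomorphic form of weight $k\ge2$ outside the span of the CM forms.

**Remark 1.4.** Take two positive definite integral quadratic forms in an even number of variables, in the same genus, with different theta series. By Siegel's theorem, the difference of the theta series is a cusp form. So, among the integers at which the two representation numbers differ, each is the larger one half of the time. The same holds for the comparison of one form with its genus average.

**Remark 1.5.** Theorem 1.3 uses logarithmic averages because it relies on Tao's theorem [Ta], which is uniform in the multiplicative functions. We need this uniformity, as our functions vary with $x$. We do not use the recent qualitative theorem for ordinary averages [OA], and we do not claim that the sign changes have a natural density.

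## 2. Notation and outline of the proof

The letter $p$ denotes a prime and $q$ a prime power. We call $q$ a *component* of $n$, and write $q\|n$, if $q\mid n$ and $(q,n/q)=1$. We write $e(t)=e^{2\pi it}$. Implied constants may depend on the cusp form.

A set of primes $\mathcal G$ is *thick* if $|\mathcal G\cap(y,2y]|\gg y/\log y$ for all large $y$. There is then $\alpha>0$ such that
$$\sum_{\substack{w<p\le z\\p\in\mathcal G}}\frac1p\ge\alpha\sum_{w<p\le z}\frac1p-O\Big(\frac1{\log w}\Big)\qquad(2\le w\le z).\tag{2.1}$$

A set $\mathcal N$ of positive integers is *multiplicative* if $\mathbf 1_{\mathcal N}$ is multiplicative. Put
$$\delta_{\mathcal N}(x)=\prod_{p\le x,\ p\notin\mathcal N}\Big(1-\frac1p\Big).$$
By [Te, Theorem III.3.5] and Mertens' theorem, uniformly in $\mathcal N$ and $1\le d\le x$,
$$|\mathcal N\cap[1,x]|\ll x\delta_{\mathcal N}(x),\qquad\delta_{\mathcal N}(x/d)\ll\delta_{\mathcal N}(x)\log(2d).\tag{2.2}$$
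We also have $\delta_{\mathcal N}(\sqrt x)\asymp\delta_{\mathcal N}(x)\gg1/\log x$.

**Decomposition into newforms.** Rescaling the variable by the width of the cusp, we may assume that the group is $\Gamma_1(M)$. In the holomorphic case we divide $a(n)$ by $n^{(k-1)/2}$. By newform theory, $a(n)$ is then a finite linear combination of sequences $\mathbf 1_{l\mid n}\lambda_\pi(n/l)$ with $l\mid M$. Here $\pi$ is the cuspidal representation attached to a newform of level dividing $M$, and $\lambda_\pi(n)$ is its normalized coefficient.

Only finitely many characters $\chi$ satisfy $\pi'\simeq\pi\otimes\chi$ for two of these representations, possibly equal. Let $Q$ be any common multiple of $M$ and of their conductors. Choose representatives $\pi_1,\dots,\pi_J$ of the twist classes, with nebentypus characters $\psi_j$. Put
$$\lambda_j(m)=\lambda_{\pi_j}(m)\mathbf 1_{(m,Q)=1},\qquad\mathcal N_j=\{m:\lambda_j(m)\ne0\},\qquad\delta_j=\delta_{\mathcal N_j}.$$
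Let $u_j=\lambda_j/|\lambda_j|$ on $\mathcal N_j$ and $u_j=0$ elsewhere. This function is multiplicative. Since $\lambda_j=\psi_j\overline{\lambda_j}$, we have $u_j^2=\psi_j$ on $\mathcal N_j$.

Let $H_j\subset(\mathbb Z/Q\mathbb Z)^\times$ be the intersection of the kernels of the $\chi$ with $\pi_j\otimes\chi\simeq\pi_j$. Every element of $\mathcal N_j$ lies in $H_j$ modulo $Q$.

Write $n=dm$ with $d\mid Q^\infty$ and $(m,Q)=1$, and let $b$ be the class of $m$ modulo $Q$. Twisting characters are constant on this class. So $a(dm)$ is a linear combination of the $\lambda_j(m)$ whose coefficients depend only on $d$ and $b$. Choose $w_j(b)$ with $w_j(b)^2=\overline{\psi_j(b)}$, so that $w_j(b)\lambda_j(m)$ is real. Taking real parts, we get
$$a(dm)=\sum_{j\in\mathcal J(d,b)}\gamma_j(d,b)\,w_j(b)\lambda_j(m)\qquad(m\equiv b\bmod Q).\tag{2.3}$$
Here the $\gamma_j(d,b)$ are real, and $\mathcal J(d,b)$ is the set of $j$ with $\gamma_j(d,b)\ne0$ and $b\in H_j$. We discard the indices that lie in no $\mathcal J(d,b)$, and put
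$$\delta(x)=\max_j\delta_j(x).$$
By (2.2), for every $z\ge0$,
$$\#\{dm\le y:\ d>z,\ a(dm)\ne0\}\ll y\delta(y)\sum_{d\mid Q^\infty,\ d>z}\frac{\log(2d)}d.\tag{2.4}$$
The series converges. In particular $N(y)\ll y\delta(y)$.

**The method.** For almost every $m$ at which the terms of (2.3) do not all vanish, one term is much larger than the others and decides the sign. The analogous principle for linear combinations of $L$-functions is due to Bombieri and Hejhal [BH] and to Selberg [Sel]. For the fluctuations in size of a single sequence of eigenvalues, see [EK] and [LRS].

This principle alone does not give (1.1), because the dominant index depends on $m$. We need cancellation in $u_j$ on the set where $j$ dominates, and this set is not multiplicative. It is cut out by inequalities $D(m)>0$, where $D=\log|\lambda_j/\lambda_i|$ is additive. We show that the indicator of such an inequality is close to an average, of bounded total mass, of multiplicative functions that are close to $1$.

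Let $\mathcal U(B,x)$ be the set of multiplicative functions $g$ with
$$|g|=1,\qquad\sum_{p\le x}\frac{|1-g(p)|^2}p\le B.$$
Let $\mathcal M(B,x)$ be the set of functions $\Phi=\int g_\omega\,d\nu(\omega)$, where $(g_\omega)$ is a measurable family in $\mathcal U(B,x)$ and $\nu$ is a complex measure of total variation at most $B$. For $B\ge4$, a product of two elements of $\mathcal M(B,x)$ lies in $\mathcal M(B^2,x)$.

**Theorem 2.1.** *Let $\mathcal N$ be a multiplicative set containing thick sets of primes $\mathcal G$ and $\mathcal G'$. Let $C,K\ge1$ and $0<\varepsilon<1$. There are $B$ and $x_0$, depending only on these data, with the following property.*

*Let $x\ge x_0$, and let $D$ be a real additive function with $|D|\le C$ on $\mathcal G$ and $|D|\ge1/C$ on $\mathcal G'$. Then there is $\Phi\in\mathcal M(B,x)$ with $|\Phi|\le2$ such that, for each $y\in[\sqrt x,x]$, all but at most $\varepsilon y\delta_{\mathcal N}(x)$ integers $n\in\mathcal N\cap[1,y]$ satisfy*
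$$|D(n)|>K\qquad\text{and}\qquad|\Phi(n)-\mathbf 1_{D(n)>0}|\le\varepsilon.$$

There is no moment condition on $D$, and $D$ need not have a limit law. This is why we need neither the Sato–Tate law nor the Ramanujan bound, and can treat Maass forms. We prove Theorem 2.1 in Section 7 and assume it until then.

## 3. Preliminary results

**Lemma 3.1.** *There is $C\ge1$ such that the following sets of primes are thick:*

1. *$\{p\in\mathcal N_j:p\equiv b\bmod Q\}$, for each $b\in H_j$;*
2. *$\{p:u_j(p)\chi(p)\notin\{0,1\}\}$, for each Dirichlet character $\chi$;*
3. *$\{p\in\mathcal N_i\cap\mathcal N_j:\ \big|\log|\lambda_j(p)/\lambda_i(p)|\big|\le C\}$, for $i\ne j$;*
4. *$\{p:|\lambda_j(p)|>e^{1/C}|\lambda_i(p)|\}$, for $i\ne j$.*

*Proof.* Let $\mathbb E$ denote the average over $p\in(y,2y]$, and let $y\to\infty$. We use the prime number theorem for Rankin–Selberg $L$-functions. For cuspidal representations $\Pi,\Pi'$ of degree at most $4$ with central characters of finite order, it states that
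$$\mathbb E\,\lambda_\Pi\overline{\lambda_{\Pi'}}\to\mathbf 1_{\Pi\simeq\Pi'}.$$
See [WY]. This qualitative form needs no self-duality, as it follows from non-vanishing on $\Re s=1$ and the Wiener–Ikehara theorem.

The lifts $\operatorname{Ad}\pi_j$ and $\operatorname{Sym}^3\pi_j$ are isobaric sums of such representations [GJ, KS]. At primes $p\nmid Q$ we have $|\lambda_j|^2=1+\lambda_{\operatorname{Ad}\pi_j}$ and $\lambda_j^3=\lambda_{\operatorname{Sym}^3\pi_j}+2\psi_j\lambda_j$. Hence
$$\mathbb E\,\lambda_j\chi\to0,\qquad\mathbb E\,|\lambda_j|^2\chi\to\mathbf 1_{\pi_j\otimes\chi\simeq\pi_j},\qquad\mathbb E\,|\lambda_j|^6\ll1,\qquad\mathbb E\,|\lambda_i\lambda_j|^2\ge1-o(1).\tag{3.1}$$
By Ramakrishnan's theorem [Ra, Theorem 4.1.2], representations with isomorphic adjoint lifts are twists of each other. So for $i\ne j$ the function $Y=|\lambda_j|^2-|\lambda_i|^2$ satisfies $\mathbb EY^2\ge1-o(1)$.

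We shall use a consequence of Hölder's inequality. If $Z\ge0$, $\mathbb EZ\gg1$ and $\mathbb EZ^{3/2}\ll1$, then $Z\ge c$ on a proportion at least $c$ of the primes, for some $c>0$. By Markov's inequality we may also require all the $|\lambda_j(p)|$ to be bounded on this set.

For (1), take $Z=|\lambda_j|^2\mathbf 1_{p\equiv b}$, whose mean tends to $1/|H_j|$.

For (2), take $Z=|\lambda_j|-\Re(\lambda_j\chi)$. The second and sixth moments give $\mathbb E|\lambda_j|\gg1$, so $\mathbb EZ\gg1$.

For (3), take $Z=|\lambda_i\lambda_j|^2$.

For (4), take $Z=\max(Y,0)$. We have $\mathbb EY\to0$ and $\mathbb E|Y|\ge(\mathbb EY^2)^2/\mathbb E|Y|^3\gg1$, so $\mathbb EZ\gg1$. ∎

**Lemma 3.2.** *Let $u$ take at each prime either the value $0$ or an $R$-th root of unity, and suppose that $\mathcal T=\{p:u(p)\notin\{0,1\}\}$ is thick. For fixed $B$, as $x\to\infty$,*
$$\sum_{p\le x}\frac{|u(p)|-\Re\big(u(p)g(p)p^{-it}\big)}p\longrightarrow\infty$$
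*uniformly for $g\in\mathcal U(B,x)$ and $|t|\le x^2$.*

*Proof.* All terms are non-negative. For $p\in\mathcal T$ the numerator is
$$\tfrac12|u(p)g(p)-p^{it}|^2\ge\tfrac14|u(p)-p^{it}|^2-\tfrac12|1-g(p)|^2.$$
It is therefore enough to find a fixed $\eta>0$ such that the sum of $1/p$ over $p\in\mathcal T\cap[1,x]$ with $|u(p)-p^{it}|\ge\eta$ tends to infinity uniformly.

Let $\alpha$ be as in (2.1) for $\mathcal T$. For small $\eta\le2/R$ there is a non-negative trigonometric polynomial on the unit circle, of mean at most $\alpha/2$, which is at least $1$ within distance $\eta$ of every $R$-th root of unity.

If $|t|\le\eta(\log x)^{-1/2}$, then every $p\in\mathcal T$ with $\log p\le\sqrt{\log x}$ qualifies. Indeed $|p^{it}-1|\le\eta$, while $|u(p)-1|\ge4/R$.

Otherwise put $w=\exp((\log x)^{3/4})$. For each fixed integer $k\ne0$, the Vinogradov–Korobov bound for $\zeta'/\zeta$ gives
$$\sum_{w<p\le x}p^{-1-ikt}=\log\zeta\Big(1+\frac1{\log x}+ikt\Big)-\log\zeta\Big(1+\frac1{\log w}+ikt\Big)+O(1)=O(1).$$
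Evaluate the trigonometric polynomial at $p^{it}$ and sum with weight $1/p$. Comparing with (2.1), we see that the qualifying primes contribute at least $\frac\alpha2\sum_{w<p\le x}1/p-O(1)$, which tends to infinity. ∎

For a sequence $F$ and $1\le h\le X$, put
$$\|F\|_{X,h}=\frac1{hX}\int_X^{2X}\Big|\sum_{y<n\le y+h}F(n)\Big|\,dy.$$
From the definition,
$$\|F\|_{X,h}\le\frac1X\sum_{n\le3X}|F(n)|,\qquad\|\mathbf 1_{d\mid n}F(n/d)\|_{X,h}=\frac1d\|F\|_{X/d,h/d}.\tag{3.2}$$
If $|F|\le1$, we also have
$$\Big|\sum_{X<n\le2X}F(n)\Big|\le X\|F\|_{X,h}+O(h).\tag{3.3}$$

**Lemma 3.3.** *Let $\mathcal N$ be a multiplicative set containing a thick set of primes. Put $\mu=\mu_{\mathcal N}(X)=|\mathcal N\cap(X,2X]|/X$. Then $\mu\asymp\delta_{\mathcal N}(X)$ for large $X$. Moreover, for every $\eta>0$ there is $A$ such that, for large $X$ and $1\le h\le X^{1/20}$,*
$$\|\mathbf 1_{\mathcal N}-\mu\|_{X,h}\le\eta\delta_{\mathcal N}(X)+\frac Ah,\qquad\|F\|_{X,h}\le\eta\delta_{\mathcal N}(X)+\frac Ah.$$
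*The second bound holds for every multiplicative $F$ with $|F|=\mathbf 1_{\mathcal N}$ and*
$$\widehat M(F;X):=\min_{|t|\le X}\sum_{p\le X}\frac{|F(p)|-\Re(F(p)p^{-it})}p\ge A.$$

*Proof.* In this proof write $\delta=\delta_{\mathcal N}(X)$. By (2.2), $\mu\ll\delta$. For the lower bound, count the products $rp\in(X,2X]$ with $r\in\mathcal N$, $r\le X^{1/3}$ and $p$ in the thick set. This gives
$$\mu\gg\frac1{\log X}\sum_{\substack{r\le X^{1/3}\\r\in\mathcal N}}\frac1r\ge\frac1{\log X}\prod_{\substack{p\le X\\p\notin\mathcal N}}\Big(1+\frac1p\Big)^{-1}\sum_{\substack{r\le X^{1/3}\\r\text{ squarefree}}}\frac1r\gg\delta.$$

We now apply Theorem 1.9 and Corollary 1.10(i) of [MR2], whose non-vanishing hypothesis is (2.1). They give a number $A_0=A_0(\mathcal N,\eta)$ with the following property. If $X$ is large, $A_0/\delta\le h\le X^{1/20}$ and $\widehat M(F;X)\ge A_0$, then
$$\Big|\sum_{y<n\le y+h}\mathbf 1_{\mathcal N}(n)-h\mu\Big|\le\eta h\delta,\qquad\Big|\sum_{y<n\le y+h}F(n)\Big|\le\eta h\delta\tag{3.4}$$
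for all but at most $\eta X$ integers $y\in[X,2X]$.

The sum of $|\mathcal N\cap(y,y+h]|$ over all integers $y\in[X,2X]$ is $h\mu X+O(X)$. By the first inequality in (3.4), the exceptional $y$ contribute $O(\eta h\delta X+X)$ to this sum. Replacing a real $y$ by its integer part changes each short sum by $O(1)$. So both norms are $O(\eta\delta+1/h)$.

If $h<A_0/\delta$, both norms are $O(\delta)=O(A_0/h)$ by (2.2) and (3.2). The lemma follows on rescaling $\eta$. ∎

## 4. How to select the dominant newform

**Proposition 4.1.**

*(i) Fix $d$ and $b$. For all but $o(x\delta(x))$ integers $m\le x$ with $m\equiv b\bmod Q$, we have $a(dm)\ne0$ if and only if $m\in\bigcup_{j\in\mathcal J(d,b)}\mathcal N_j$.*

*(ii) Let $P$ be $Q$-periodic with $|P|\le1$, and let $\varepsilon>0$. There is $B$ such that, for each large $x$, there is a sequence $s^\flat$ with*
$$\sum_{n\le y}|P(n)s(n)-s^\flat(n)|\le\varepsilon y\delta(x)\qquad(x^{2/3}\le y\le x),$$
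*which is a sum of at most $B$ terms*
$$\xi\,\mathbf 1_{d\mid n}\,(u_j\chi\Phi)(n/d),\qquad|\xi|\le1,\quad d\le B,\quad\chi\bmod Q,\quad\Phi\in\mathcal M(B,x).\tag{4.1}$$

*Proof.* By (2.4), we can choose $z$ so that the integers $dm$ with $d>z$ contribute at most $\frac\varepsilon2y\delta(x)$ in (ii). Thus both parts involve only finitely many pairs $(d,b)$. Choose $K\ge1$ such that $e^K|\gamma_j(d,b)|>J|\gamma_i(d,b)|$ for all these pairs and all $i,j\in\mathcal J(d,b)$.

For $i\ne j$ define an additive function $D_{ij}$ by
$$D_{ij}(q)=\begin{cases}\log|\lambda_j(q)/\lambda_i(q)|&\text{if }q\in\mathcal N_i\cap\mathcal N_j,\\\Lambda&\text{otherwise,}\end{cases}\qquad\Lambda=1+\sum_{\substack{q\le x\\q\in\mathcal N_i\cap\mathcal N_j}}|D_{ij}(q)|.$$
For $m\in\mathcal N_j\cap[1,x]$, we have $D_{ij}(m)>0$ if and only if $|\lambda_j(m)|>|\lambda_i(m)|$.

By parts (3) and (4) of Lemma 3.1, Theorem 2.1 applies to $\mathcal N_j$ and $D_{ij}$. The dependence of $D_{ij}$ on $x$ is allowed there. Apply it with a small parameter $\varepsilon_1$, and call the resulting function $\Phi_{ij}$. For $y\in[\sqrt x,x]$, the exceptional integers $m\le y$, over all pairs $i\ne j$, number $O(\varepsilon_1y\delta(x))$.

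Let $m\equiv b$ be non-exceptional, and suppose that $\lambda_j(m)\ne0$ for some $j\in\mathcal J(d,b)$. Then the largest of these $|\lambda_j(m)|$ exceeds $e^K$ times each of the others. By the choice of $K$, the corresponding term determines the sign of (2.3). Since $\varepsilon_1$ is arbitrary, this proves (i).

It also shows that, for every non-exceptional $m\equiv b$,
$$s(dm)=\sum_{j\in\mathcal J(d,b)}\operatorname{sgn}(\gamma_j(d,b))\,w_j(b)u_j(m)\prod_{\substack{i\in\mathcal J(d,b)\\i\ne j}}\mathbf 1_{D_{ij}(m)>0}.$$
Replace each indicator by $\Phi_{ij}(m)$. The result differs from $s(dm)$ by $O(1)$ at exceptional $m$, by $O(\varepsilon_1)$ at the other $m\in\bigcup_j\mathcal N_j$, and by $0$ elsewhere. If $y\ge x^{2/3}$ and $x$ is large, then $y/d\ge\sqrt x$. So the total error over $dm\le y$ is $O_z(\varepsilon_1y\delta(x))$, which is acceptable for small $\varepsilon_1$.

Finally, $P(dm)=P(db)$. Detecting the condition $m\equiv b$ with characters modulo $Q$ gives terms of the form (4.1). ∎

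## 5. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* We first show that for every $\varepsilon>0$ there is $A$ such that, for large $X$,
$$\|s\|_{X,h}\le\varepsilon\delta(X)\qquad\big(A/\delta(X)\le h\le X^{1/40}\big).\tag{5.1}$$
Apply Proposition 4.1(ii) with $P=1$, $x=3X$ and $\varepsilon/6$. By (3.2), $\|s-s^\flat\|_{X,h}\le\frac\varepsilon2\delta(X)$.

Each term (4.1) is an integral of sequences $\mathbf 1_{d\mid n}F(n/d)$, where $F=u_j\chi g$ and $g\in\mathcal U(B,x)$. We have $|F|=\mathbf 1_{\mathcal N_j}$. By Lemmas 3.1(2) and 3.2, $\widehat M(F;X/d)\to\infty$ uniformly in $g$. So Lemma 3.3 and (3.2) give, for every $\eta>0$,
$$\|s^\flat\|_{X,h}\ll_B\eta\delta(X)+A'/h,\qquad A'=A'(\eta).$$
Choosing $\eta$ small in terms of $B$ and $\varepsilon$, and then $A$ large, we obtain (5.1).

Next we count the non-zero terms. For each $j$ fix a pair $(d,b)$ with $j\in\mathcal J(d,b)$. Given $X$, choose $j$ with $\delta_j(X)=\delta(X)$. For $m\in\mathcal N_j$, both $m$ and $b$ lie in $H_j$, so
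$$\mathbf 1_{m\equiv b}=\frac1{|H_j|}+\frac1{\varphi(Q)}\sum_{\chi|_{H_j}\ne1}\overline\chi(b)\chi(m).\tag{5.2}$$
For each $\chi$ in this sum, Lemma 3.1(1) shows that Lemma 3.2 applies to $u=\chi\mathbf 1_{\mathcal N_j}$. Put $G(m)=|s(dm)|\mathbf 1_{\mathcal N_j}(m)\mathbf 1_{m\equiv b}$. Lemma 3.3 and Proposition 4.1(i) give, for every $\eta>0$ and large $X$,
$$\Big\|G-\frac{\mu_{\mathcal N_j}(X/d)}{|H_j|}\Big\|_{X/d,h/d}\ll\eta\delta(X)+\frac{A'}h.$$
Here $\mu_{\mathcal N_j}(X/d)\gg\delta(X)$. Take $\eta$ small and $A$ large. By Markov's inequality,
$$\sum_{y<n\le y+h}|s(n)|\ge\sum_{y/d<m\le(y+h)/d}G(m)\ge c_0h\delta(X)\tag{5.3}$$
for all $y\in[X,2X]$ outside a set of measure $\varepsilon X/2$. The constant $c_0>0$ does not depend on $\varepsilon$.

Integrating (5.3) over $y$ gives $N(3X)\gg X\delta(X)$. Together with (2.4), this shows that
$$N(x)\asymp x\delta(x).\tag{5.4}$$
Now use (5.1) with $c_0\varepsilon^2/2$ in place of $\varepsilon$. By Markov's inequality, $|\sum_{y<n\le y+h}s(n)|\le\varepsilon c_0h\delta(X)$ outside another set of measure $\varepsilon X/2$. With (5.3) and (5.4), this proves both inequalities of the theorem.

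Finally take $\varepsilon=1/2$ and $h=AX/N(X)$. Each non-exceptional interval contains a sign change. A given sign change lies in $(y,y+h]$ for a set of $y$ of measure at most $h$. Hence $S(3X)\ge X/(2h)\gg N(3X)$. ∎

*Proof of Theorem 1.1.* Take $h=A/\delta(X)\ll A\log X$ in (5.1) and (3.3). We get $\sum_{X<n\le2X}s(n)=o(X\delta(X))$. Summing over dyadic intervals between $\sqrt x$ and $x$ and using (5.4), we find that $N^+(x)-N^-(x)=o(N(x))$.

Now let the form be holomorphic. Then the primes in $\mathcal N_j$ form a Chebotarev set, up to $O(x(\log x)^{-1-c})$ exceptions below $x$, for some $c>0$. Indeed:

- in weight $1$ this follows from [DeS];
- for a CM newform of weight at least $2$, the set is that of the split primes;
- for any other newform it is the set of all primes [Ser, Théorème 15].

The same is therefore true for each intersection $\mathcal N_I=\bigcap_{j\in I}\mathcal N_j$. Let $\alpha_I$ be the density of its primes. Put $\alpha^*=\max_j\alpha_{\{j\}}>0$ and $\beta=1-\alpha^*$. Then $\delta(x)\asymp(\log x)^{-\beta}$.

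Fix $(d,b)$ and a non-empty $I\subset\mathcal J(d,b)$. We claim that
$$x^{-1}(\log x)^\beta\,\#\{m\le x:m\in\mathcal N_I,\ m\equiv b\bmod Q\}$$
has a limit. If $\alpha_I<\alpha^*$, the limit is $0$ by (2.2). If $\alpha_I=\alpha^*$, Wirsing's theorem [Wi] gives
$$|\mathcal N_I\cap[1,x]|\sim\frac{e^{-\gamma\alpha^*}}{\Gamma(\alpha^*)}\frac x{\log x}\prod_{p\le x}\sum_{k\ge0}\frac{\mathbf 1_{\mathcal N_I}(p^k)}{p^k}\sim c_I\,x(\log x)^{-\beta},$$
where $\gamma$ is Euler's constant. Pick $j\in I$ and use (5.2). The primes in $\mathcal N_j\setminus\mathcal N_I$ have density zero, so Lemma 3.2 applies to $\chi\mathbf 1_{\mathcal N_I}$ whenever $\chi|_{H_j}\ne1$. By Lemma 3.3 and (3.3), these characters contribute $o(x\delta(x))$. This proves the claim.

Proposition 4.1(i), inclusion–exclusion and the tail bound (2.4) now show that $N(x)(\log x)^\beta/x$ has a limit $\rho$. It is positive by (5.4). ∎

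## 6. Proof of Theorem 1.3

We use Tao's theorem [Ta, Theorem 1.3], which reads as follows. Let $a_1,a_2\ge1$ and $b_1,b_2$ be integers with $a_1b_2\ne a_2b_1$. Let $\varepsilon>0$, let $A$ be large in terms of these data, and let $x\ge\omega\ge A$. Let $F_1,F_2$ be multiplicative and bounded by $1$, with
$$\sum_{p\le x}\frac{1-\Re(F_1(p)\overline\chi(p)p^{-it})}p\ge A$$
for all $\chi$ of modulus at most $A$ and all $|t|\le Ax$. Then
$$\Big|\sum_{x/\omega<k\le x}\frac{F_1(a_1k+b_1)F_2(a_2k+b_2)}k\Big|\le\varepsilon\log\omega.\tag{6.1}$$

We first prove that, for every periodic $P$ and every $\ell\ge1$,
$$\sum_{n\le x}\frac{P(n)s(n)s(n+\ell)}n=o(\log x).\tag{6.2}$$
We may assume that $|P|\le1$ and, after enlarging $Q$, that $P$ is $Q$-periodic. It is enough to treat the range $x^{2/3}<n\le x-\ell$, since we can then iterate with $x^{2/3}$ in place of $x$.

Use Proposition 4.1(ii) to approximate $Ps$ with parameter $\varepsilon$. The approximant is bounded by $B^2$. Then approximate $s$ with parameter $\varepsilon/B^2$. By partial summation, the two replacements change the sum by $O(\varepsilon\log x)$. What remains is an integral, of total mass $O_\varepsilon(1)$, of sums
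$$\sum_{\substack{x^{2/3}<n\le x-\ell\\d_1\mid n,\ d_2\mid n+\ell}}\frac1nF_1\Big(\frac n{d_1}\Big)F_2\Big(\frac{n+\ell}{d_2}\Big).$$
Here $d_1,d_2=O_\varepsilon(1)$, both functions are multiplicative and bounded by $1$, and $F_1=u_j\chi g$ with $g\in\mathcal U(B,x)$.

If the two congruences are compatible, write $n=[d_1,d_2]k+n_0$. The resulting linear forms in $k$ have determinant $[d_1,d_2]\ell/(d_1d_2)\ne0$. Lemmas 3.1(2) and 3.2 verify Tao's hypothesis uniformly in $g$. By (6.1) with $\omega=x^{1/3}$, each sum is $o(\log x)$ uniformly. This proves (6.2).

Call a bounded sequence $F$ *limit-periodic* if, for every $\varepsilon>0$, there is a periodic $P$ with $\limsup x^{-1}\sum_{n\le x}|F(n)-P(n)|\le\varepsilon$. Such sequences have mean values, and they are closed under sums, products and shifts.

Each $\mathbf 1_{\mathcal N_j}$ is limit-periodic. If $\delta_j(x)\to0$, take $P=0$. Otherwise $\sum_{q\notin\mathcal N_j}1/q<\infty$, and we truncate the product $\mathbf 1_{\mathcal N_j}(m)=\prod_{q\notin\mathcal N_j}(1-\mathbf 1_{q\|m})$. By Proposition 4.1(i) and (2.4), $|s|$ is limit-periodic too. Hence $N(x)/x$ has a limit $\rho$, which is positive by hypothesis.

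Put
$$U_\ell(n)=|s(n)s(n+\ell)|\prod_{0<i<\ell}(1-|s(n+i)|).$$
This sequence is limit-periodic; let $\rho_\ell$ be its mean. At most $x/L+1$ non-zero coefficients up to $x$ are followed by a gap longer than $L$. Hence $\sum_\ell\rho_\ell=\rho$.

The sign changes across a gap of length $\ell$ are counted by $\frac12U_\ell(n)(1-s(n)s(n+\ell))$. Approximating $U_\ell$ by periodic sequences and using (6.2), we see that this has logarithmic mean $\rho_\ell/2$. Summing over $\ell\le L$ and letting $L\to\infty$ completes the proof. ∎

## 7. Proof of Theorem 2.1

In this section write $\delta=\delta_{\mathcal N}(x)$, and let $\mathcal Q$ be the set of prime powers in $\mathcal N\cap[1,x]$. We use large parameters $u$ and $L$ and a small parameter $\eta\in(0,1)$. They will be chosen in this order, independently of $x$ and $D$.

**Step 1: the scale.** The function
$$\sigma\longmapsto\sum_{q\in\mathcal Q}\frac1q\min\Big(1,\frac{D(q)^2}{\sigma^2}\Big)$$
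is continuous and tends to $0$ at infinity. At $\sigma_0=\max(K,2C)$ it is at least $(C\sigma_0)^{-2}\sum_{p\in\mathcal G',\,p\le x}1/p$, which exceeds $L$ for large $x$. So we can fix $\sigma\ge\sigma_0$ with
$$\sum_{q\in\mathcal Q}\frac1q\min\Big(1,\frac{D(q)^2}{\sigma^2}\Big)=L.\tag{7.1}$$
Call $q\in\mathcal Q$ *heavy* if $|D(q)|>\sigma$, and *light* otherwise. The *mass* of a set of prime powers is the sum of their reciprocals. The heavy prime powers have mass at most $L$.

**Step 2: rounding the heavy values.** We divide the heavy prime powers into cells. Each heavy $q\le2/\eta$ forms a cell by itself. List the others in non-decreasing order of $D(q)$. Cut the list into consecutive cells $\mathcal C_1,\dots,\mathcal C_T$, each of mass at most $\eta$, and all but the last of mass at least $\eta/2$. Then $T\eta\le2L+1$, and the total number of cells is bounded in terms of $L$ and $\eta$.

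Let $d_i^-$ and $d_i^+$ be the least and greatest values of $D$ on $\mathcal C_i$. By construction,
$$d_i^+\le d_{i+1}^-.\tag{7.2}$$

We attach three quantities to an integer $n$:

- $V(n)$ is the sum of $D(q)$ over the light components of $n$;
- $\boldsymbol\omega(n)$ is the vector that counts the components of $n$ in each cell, and $|\boldsymbol\omega(n)|$ is the sum of its entries;
- $W(n)$ is the sum, over the heavy components $q$ of $n$, of the least value of $D$ on the cell of $q$.

Note that $W(n)$ depends only on $\boldsymbol\omega(n)$. Also $V(n)+W(n)\le D(n)$ whenever all components of $n$ lie in $\mathcal Q$.

**Step 3: a random model.** For $p\le x$, let $\xi_p$ be independent random variables. Each takes the value $1$ or a power of $p$ in $\mathcal Q$, with probability proportional to the reciprocal of the value. Each normalizing factor lies in $[1,2]$. Put $\mathbf r=\prod_p\xi_p$. For every $r$ in the support of $\mathbf r$, and so for every $r\in\mathcal N\cap[1,x]$,
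$$\mathbb P(\mathbf r=r)=\frac1{rZ},\qquad Z\ll\delta\log x.\tag{7.3}$$

Put $v=\mathbb EV(\mathbf r)$. Let $\mathcal E$ be the set of $r$ in the support for which at least one of the following holds:

- (a) $|D(r)|\le3\sigma$;
- (b) $|V(r)-v|>L\sigma$ or $|\boldsymbol\omega(r)|>L^2$;
- (c) $V(r)+W(r)<\frac32\sigma<D(r)$.

We claim that, with an absolute implied constant,
$$\mathbb P(\mathbf r\in\mathcal E)\ll L^{-1/2}+\eta e^{2L}.\tag{7.4}$$

For (a) we use Esseen's form of the Kolmogorov–Rogozin inequality [Es]. For independent real random variables $X_p$, with independent copies $X_p'$, it states that
$$\sup_t\mathbb P\Big(t\le\sum_pX_p\le t+\sigma\Big)\ll\Big(\sum_p\mathbb E\min\Big(1,\frac{(X_p-X_p')^2}{\sigma^2}\Big)\Big)^{-1/2}.$$
Take $X_p=D(\xi_p)$. The event $\xi_p=q$, $\xi_p'=1$ has probability at least $1/(4q)$. By (7.1), the sum on the right is at least $L/4$. So (a) has probability $O(L^{-1/2})$.

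For (b), equation (7.1) gives $\operatorname{Var}V(\mathbf r)\le L\sigma^2$ and $\mathbb E|\boldsymbol\omega(\mathbf r)|\le L$. So (b) has probability at most $2/L$.

For (c), write $r=r'q_1\cdots q_k$. Here $q_1,\dots,q_k$ are the components of $r$ in $\mathcal C_1\cup\dots\cup\mathcal C_T$, say with $q_l\in\mathcal C_{i_l}$. No rounding affects $r'$, so $V(r')+W(r')=D(r')$. Thus (c) forces $k\ge1$ and
$$\sum_{l\le k}d_{i_l}^-<\tfrac32\sigma-D(r')<\sum_{l\le k}d_{i_l}^+.\tag{7.5}$$
Fix $r'$ and $k$. By (7.2), each line in the direction $(1,\dots,1)$ contains at most one point $(i_1,\dots,i_k)\in\{1,\dots,T\}^k$ that satisfies (7.5). At most $kT^{k-1}$ such lines meet this grid. By (7.3), $\mathbb P(\mathbf r=r)=\mathbb P(\mathbf r=r')/(q_1\cdots q_k)$. Since each $\mathcal C_i$ has mass at most $\eta$, the probability of (c) is at most
$$\sum_{r'}\mathbb P(\mathbf r=r')\sum_{k\ge1}\frac{kT^{k-1}\eta^k}{k!}\le\eta e^{T\eta}\le\eta e^{2L+1}.$$
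This proves (7.4).

**Step 4: return to the integers.** Let $y\in[\sqrt x,x]$. Call $n\in\mathcal N\cap[1,y]$ *good* if $n=rp$ with $p\in\mathcal G$, $p\nmid r$ and $r\notin\mathcal E$.

The elements of $\mathcal N$ with no component in $\mathcal G\cap(y^{1/u},y]$ form a multiplicative set. By (2.1) and (2.2), there are $O(u^{-\alpha}y\delta)$ of them up to $y$.

Any other $n$ that is not good has the form $rp$ with $r\in\mathcal E$ and $r\le y^{1-1/u}$. For each such $r$ there are $O(uy/(r\log y))$ choices of $p$. By (7.3) and (7.4), the number of $n\in\mathcal N\cap[1,y]$ that are not good is therefore
$$\ll\big(u^{-\alpha}+uL^{-1/2}+u\eta e^{2L}\big)\,y\delta.$$
We choose $u$, then $L$, then $\eta$, so that this number is at most $\varepsilon y\delta$.

**Step 5: the approximating function.** Fix smooth functions $\kappa_0,\kappa_1:\mathbb R\to[0,1]$ as follows. The function $\kappa_0$ equals $1$ on $[-L-1,L+1]$ and vanishes outside $[-L-2,L+2]$. The function $\kappa_1$ vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put
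$$\Phi_0(n)=\mathbf 1_{|\boldsymbol\omega(n)|\le L^2}\;\kappa_0\Big(\frac{V(n)-v}\sigma\Big)\,\kappa_1\Big(\frac{V(n)+W(n)}\sigma\Big).$$

Let $n=rp$ be good. Since $|D(p)|\le C\le\sigma/2$, the prime $p$ is light. So $\boldsymbol\omega(n)=\boldsymbol\omega(r)$ and $|V(n)-V(r)|\le\sigma/2$. As (b) fails for $r$, the first two factors of $\Phi_0(n)$ equal $1$. As (a) fails, $|D(n)|>\frac52\sigma>K$, and $D(n)$ has the sign of $D(r)$.

If $D(n)<0$, then $V(n)+W(n)<0$. If $D(n)>0$, the failure of (c) gives $V(r)+W(r)\ge\frac32\sigma$, so $V(n)+W(n)\ge\sigma$. In both cases,
$$\Phi_0(n)=\mathbf 1_{D(n)>0}.$$

It remains to approximate $\Phi_0$ uniformly by an element of $\mathcal M(B,x)$. For a vector $\mathbf k$ of non-negative integers indexed by the cells, let $W_{\mathbf k}$ be the corresponding value of $W$. Put
$$\Psi_{\mathbf k}(t)=\kappa_0(t)\,\kappa_1\Big(t+\frac{v+W_{\mathbf k}}\sigma\Big).$$
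The support and the derivatives of $\Psi_{\mathbf k}$ are bounded independently of the translation. Hence $\widehat\Psi_{\mathbf k}(\tau)\ll_L(1+|\tau|)^{-2}$.

Let $\boldsymbol\theta$ range over the unit cube with one coordinate for each cell. By Fourier inversion,
$$\Phi_0(n)=\sum_{|\mathbf k|\le L^2}\int\!\!\int_{\mathbb R}\widehat\Psi_{\mathbf k}(\tau)\,e\Big(-\boldsymbol\theta\cdot\mathbf k-\frac{\tau v}\sigma\Big)\,g_{\boldsymbol\theta,\tau}(n)\,d\tau\,d\boldsymbol\theta,$$
where
$$g_{\boldsymbol\theta,\tau}(n)=e\big(\boldsymbol\theta\cdot\boldsymbol\omega(n)+\tau V(n)/\sigma\big).$$
Each $g_{\boldsymbol\theta,\tau}$ is multiplicative and has modulus $1$. By (7.1),
$$\sum_{p\le x}\frac{|1-g_{\boldsymbol\theta,\tau}(p)|^2}p\le4L+4\pi^2\tau^2L.$$

Define $\Phi$ by restricting the integral to $|\tau|\le\tau_0$. The number of vectors $\mathbf k$ is bounded in terms of $L$ and $\eta$. So, for $\tau_0$ large in terms of $L$, $\eta$ and $\varepsilon$, we have $|\Phi-\Phi_0|\le\varepsilon$ everywhere, and in particular $|\Phi|\le2$. Finally $\Phi\in\mathcal M(B,x)$, with $B$ depending only on $L$, $\eta$ and $\tau_0$. ∎
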